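\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\title{Riesz transforms and uniform rectifiability in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ve}{\varepsilon}
\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ha}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Stop}{\operatorname{Stop}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
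\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\begin{abstract}
Let $E$ be a $(Q-1)$-Ahlfors regular subset of a Carnot group of homogeneous dimension $Q\ge3$. We prove that the Riesz transform, whose kernel is the horizontal gradient of the fundamental solution of a sub-Laplacian, is bounded in $L^2(E)$ if and only if $E$ is uniformly rectifiable. The latter means that $E$ has corona decompositions into flat trees and that its vertical $\beta$-numbers satisfy the square Carleson condition. This solves the codimension one David--Semmes problem for all these groups, in every step. The proof uses no formula for the kernel, and no antisymmetry or positivity.
\end{abstract}

\maketitle

\section{Introduction}

A central problem in harmonic analysis asks how much of the geometry of a set can be read from a single singular integral. David and Semmes \cite{DS} conjectured that an Ahlfors regular subset of Euclidean space is uniformly rectifiable as soon as the Riesz transform of the corresponding dimension is bounded on it. This was proved in dimension one by Mattila, Melnikov and Verdera \cite{MMV}, and in codimension one by Nazarov, Tolsa and Volberg \cite{NToV}. A recent preprint \cite{OAI} treats the remaining dimensions.

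The first non-Euclidean kernels whose boundedness detects rectifiability were found by Chousionis and Li \cite{CL}. They are nonnegative and act on $1$-dimensional subsets of the Heisenberg group. One kernel of that family is now known to characterize the regular subsets of regular curves \cite{FO1,CLZ}. The motivation given in \cite{CL}, however, lies in codimension one. The kernel that governs removable sets for Lipschitz harmonic functions in a Carnot group is the horizontal gradient of the fundamental solution.

Much less has been published about that kernel. It is bounded on intrinsic $C^{1,\alpha}$ graphs in groups of step two \cite{CFO,CLZ2}, and on intrinsic Lipschitz graphs in the first Heisenberg group that satisfy a Dini condition \cite{FO2}. It is unbounded on certain self-similar sets \cite{CM,CMT}, and even on certain intrinsic Lipschitz graphs \cite{CLY}. In this paper we determine all the regular sets of codimension one on which it is bounded.

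Let $\G$ be a \emph{Carnot group} with Lie algebra $V_1\oplus\dots\oplus V_s$ and homogeneous dimension $Q\ge3$, and put $n=Q-1$. Fix a basis $X_1,\dots,X_m$ of $V_1$. It determines the horizontal gradient $\nabla$, the sub-Laplacian $\cL=\sum X_i^2$, the Carnot--Carath\'eodory metric $d$, and the homomorphism $\pi:\G\to\R^m$ onto the first layer. Let $\Gamma$ be the homogeneous fundamental solution of $-\cL$, and let $K=\nabla\Gamma$.

A closed set $E$ is \emph{$n$-regular} if $\mu=\ha^n|_E$ satisfies
$$C_0^{-1}r^n\le\mu(B(p,r))\le C_0r^n,\qquad p\in E,\ 0<r<\diam E .$$
The \emph{Riesz transform} is \emph{bounded in $L^2(E)$} if the operators
$$\cR_rg\,(p)=\int_{d(p,q)>r}K(q^{-1}p)g(q)\,d\mu(q),\qquad r>0,$$
are uniformly bounded in $L^2(\mu)$.

We call the functions $c+a\cdot\pi$ \emph{affine}. Their zero sets, for $a\ne0$, are the \emph{vertical hyperplanes}. Let $\Delta$ be the David cubes of $E$, with centres $z_P$ and sizes $\ell(P)$; these are recalled in Section \ref{s:prelim}. Put
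$$\beta(P)^2=\inf_{\Pi}\ \ell(P)^{-n-2}\int_{B(z_P,2\ell(P))}\dist(q,\Pi)^2\,d\mu(q),$$
where $\Pi$ runs over the vertical hyperplanes.

Given a unit vector $e\in\R^m$, let $\Pi$ be the hyperplane $\{e\cdot\pi=e\cdot\pi(z_P)\}$. We say that $P$ is \emph{$(\ve,e)$-flat} if, inside $B(z_P,\ell(P)/\ve)$, every point of either of the sets $E$, $\Pi$ is within $\ve\ell(P)$ of the other set. A \emph{tree} with top $T$ is a family of subcubes of $T$ which contains, together with any $P$, all cubes between $P$ and $T$. It is \emph{$\ve$-flat} if all its cubes are $(\ve,e)$-flat for one and the same $e$.

\begin{df}
An $n$-regular set is \emph{uniformly rectifiable} if the following two conditions hold, with constants independent of $S\in\Delta$.
\begin{itemize}
\item[(U1)] For every $\ve>0$, the subcubes of $S$ can be partitioned into $\ve$-flat trees and exceptional cubes, so that the sum of the measures of the tops and of the exceptional cubes is at most $C_\ve\mu(S)$.
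\item[(U2)] $\sum_{P\subset S}\beta(P)^2\mu(P)\le C\mu(S)$.
\end{itemize}
\end{df}

In Euclidean space this is the notion of David and Semmes. Condition (U1) contains the bilateral weak geometric lemma. It also implies that almost all of $E$ is covered by countably many intrinsic Lipschitz graphs. Our first theorem says that these conditions guarantee boundedness.

\begin{thm}\label{t:nec}
If $E\subset\G$ is uniformly rectifiable, then the Riesz transform is bounded in $L^2(E)$.
\end{thm}

The main result is the converse.

\begin{thm}\label{t:suff}
Let $E\subset\G$ be $n$-regular. If the Riesz transform is bounded in $L^2(E)$, then $E$ is uniformly rectifiable.
\end{thm}

For the qualitative conclusion, regularity can be replaced by a density assumption.

\begin{corollary}\label{c:dens}
Let $\mathfrak m$ be a Radon measure on $\G$ with $\mathfrak m(B(p,r))\le Cr^n$ for all balls and $\liminf_{r\to0}r^{-n}\mathfrak m(B(p,r))>0$ for $\mathfrak m$-a.e. $p$. If the Riesz transform is bounded in $L^2(\mathfrak m)$, then $\mathfrak m$ is carried by countably many intrinsic Lipschitz graphs.
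\end{corollary}

Let us explain the difficulties in Theorem \ref{t:suff}. In a general group there is no usable formula for $K$, and $K$ is not antisymmetric. Horizontal derivatives of harmonic functions are not harmonic, so the maximum principle on which \cite{NToV} rests is not available. Moreover, in step three and higher a set with constant horizontal normal need not be a half-space \cite{FSSC}.

We use the \emph{adjoint} transform $f$ of $\mu$, which is harmonic off $E$. Suppose that $|f|\le M$ on a tree and that $|f|$ comes close to $M$ somewhere. By the strong maximum principle, $E$ then nearly encloses a region where $f$ is constant. That region has finite perimeter, so its boundary has a flat piece, which we call a wall. The heart of the proof is to show that some nearby wall stays flat on a definite portion of $E$, down to the bottom of the tree. Here we use the potential of $\mu$ and a Liouville theorem for the Neumann problem. An induction on $M$ finishes the proof.

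Several tools come from earlier work. Compactness arguments and almost orthogonal systems of test functions are used for the Euclidean problem in \cite{NToV,JN}. The induction on $M$ is a form of the extrapolation of Carleson measures \cite{LM}. The integrations by parts are modelled on \cite{KP}, the use of a Liouville theorem on \cite{AL}, and the $\alpha$-numbers on \cite{Tolsa}. The existence of flat tangents for sets of finite perimeter is a theorem of Ambrosio, Kleiner and Le Donne \cite{AKL}.

We do not treat measures whose lower density vanishes. Nor do our theorems by themselves describe the removable sets, because a Lipschitz harmonic function gives no direct bound on the adjoint transform.

\section{Preliminaries}\label{s:prelim}

We write $a\lesssim b$ and $a\asymp b$ for inequalities whose constants depend on $\G$, $\cL$ and $C_0$, and in Section \ref{s:suff} also on the number $M_0$ introduced below.

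Put $|p|=d(0,p)$. Haar measure is invariant under left and right translations, and
\begin{equation}\label{e:conj}
|q^{-1}pq|\lesssim|p|^{1/s}|q|^{1-1/s}\qquad\text{if }|p|\le|q|.
\end{equation}
When a unit vector $e$ has been fixed we write $x=e\cdot\pi$, $X=e\cdot\nabla$ and $p\cdot te=p\exp(tX)$. Then $\dist(p,\{x=0\})=|x(p)|$. Any two points of $B(0,R)\cap\{x>\eta\}$ are joined in $\{x>\eta\}$ by a horizontal curve of length $\lesssim R$: first move both in the direction $e$. The measure $\sigma=X\one_{\{x>0\}}$ is a Haar measure of the subgroup $W=\{x=0\}$. Multiples of its left translates are called \emph{flat measures}.

Harmonic means $\cL$-harmonic. We use freely the Harnack inequality, the strong maximum principle, the interior derivative estimates and the Poincar\'e inequality on balls; see \cite{BLU,Jer}. Affine functions are harmonic. The function $\Gamma$ is smooth off the origin, homogeneous of degree $2-Q$, and $\Gamma(p^{-1})=\Gamma(p)$. Hence $K(q^{-1}p)$ is an $n$-dimensional Calder\'on--Zygmund kernel.

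The \emph{David cubes} \cite{Ch} are nested partitions of $E$ into sets $P$ of size $\ell(P)=2^{-j}\lesssim\diam E$. They satisfy $\diam P\le\ell(P)$ and $E\cap B(z_P,c_0\ell(P))\subset P$. They have small boundaries: the points of $E$ within $t\ell(P)$ of both $P$ and $E\setminus P$ have measure $\lesssim t^{c_0}\mu(P)$. For a tree $\cT$ with top $T$, let $\Stop(\cT)$ be the family of maximal subcubes of $T$ not in $\cT$. The following lemma is \cite[Lemma IV.1.12]{DS}.

\begin{lemma}\label{l:JN}
Let $a:\Delta\to[0,\infty)$. Suppose that every cube $S$ has a subset of measure at least $\mu(S)/N$ on which $\sum_{P\subset S}a(P)\one_P\le N$. Then $\sum_{P\subset S}a(P)\mu(P)\lesssim_N\mu(S)$ for every $S$.
\end{lemma}

A cube $P'$ is a \emph{$\Lambda$-neighbour} of $P$ if $\Lambda^{-1}\le\ell(P')/\ell(P)\le\Lambda$ and $d(z_P,z_{P'})\le\Lambda\ell(P)$. A cube $P\in\cT$ is \emph{$\Lambda$-interior} if $\ell(P)\le\ell(T)/\Lambda$ and all its $\Lambda$-neighbours belong to $\cT$.

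\begin{lemma}\label{l:edge}
The cubes that have a $\Lambda$-neighbour in $\cT$ but are not $\Lambda$-interior cubes of $\cT$ satisfy $\sum\mu(P)\lesssim_\Lambda\mu(T)$.
\end{lemma}

\begin{proof}
For such a cube $P$ there is $P'\in\{T\}\cup\Stop(\cT)$ with $\ell(P)\lesssim_\Lambda\ell(P')$ and $\dist(P,P')\lesssim_\Lambda\ell(P)$, such that either $\ell(P)\asymp_\Lambda\ell(P')$ or $\dist(P,E\setminus P')\lesssim_\Lambda\ell(P)$. Since boundaries are small, the cubes associated with one $P'$ contribute $\lesssim_\Lambda\mu(P')$.
\end{proof}

Let $\Lip_\Lambda(P)$ be the set of $\ell(P)^{-1}$-Lipschitz functions supported in $B(z_P,\Lambda\ell(P))$.

\begin{lemma}\label{l:bessel}
Let $\lambda$ be a measure with $\lambda(B(p,r))\lesssim r^n$ for all balls. For $b\in L^2(\lambda)$ put
$$o(P)=\sup\Big\{\ell(P)^{-n}\Big|\int gb\,d\lambda\Big|:\ g\in\Lip_\Lambda(P),\ \int g\,d\lambda=0\Big\}.$$
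Then $\sum_Po(P)^2\mu(P)\lesssim_\Lambda\|b\|_{L^2(\lambda)}^2$.
\end{lemma}

\begin{proof}
Choose one such function $g_P$ for each cube. If $\ell(P')\le\ell(P)$, then $|\int g_Pg_{P'}d\lambda|\lesssim_\Lambda\ell(P')^{n+1}/\ell(P)$, and the integral vanishes unless the supports meet. By Schur's test with weights $\ell(P)^{n/2}$, the Gram matrix of the functions $\ell(P)^{-n/2}g_P$ is bounded.
\end{proof}

Fix a cube $S$, let $\nu$ be the restriction of $\mu$ to $B(z_S,20\ell(S))$, and define
$$u(p)=\int\Gamma(q^{-1}p)\,d\nu(q),\qquad f(p)=\int K(p^{-1}q)\,d\nu(q),\qquad F=(\nabla u,f).$$
Then $\cL u=-\nu$ and $\cL f=\nabla\nu$. In particular, \emph{both $u$ and $f$ are harmonic off $E$}. Also $|\nabla^kF|\lesssim_k\dist(\cdot,E)^{-k}$ for $k\ge1$. Put
$$U(P)=\{p\in B(z_P,C_1\ell(P)):\ \dist(p,E)\ge\ell(P)/C_1\}.$$
We take $C_1$ so large that these sets are nonempty and that every $p\notin E$ near $E$ lies in some $U(P)$ with $\ell(P)\asymp\dist(p,E)$.

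Write $\cR_r\nu$ and $\cR_r^*\nu$ for the truncated integrals of $\nu$ against $K(q^{-1}p)$ and $K(p^{-1}q)$. The kernel estimates give
\begin{equation}\label{e:trunc}
F(p)=(\cR_r\nu(y),\cR_r^*\nu(y))+O(1),\qquad p\in U(P),\ y\in P,\ r\asymp\ell(P).
\end{equation}
Given $M_*$, we call $P\subset S$ \emph{good} if it contains a point at which $\sup_r(|\cR_r\nu|+|\cR_r^*\nu|)\le M_*$. Fix $1<p_0<Q/n$. Splitting $\nu$ into a near and a far part, we find $M_0\asymp1+M_*$ such that for every good $P$ and every $B=B(z_P,r)$ with $r\ge\ell(P)$,
\begin{equation}\label{e:good}
\sup_{U(P)}|F|\le M_0,\qquad\sup_B|u-u(z_P)|\le M_0r,\qquad\|F\|_{L^{p_0}(B)}\le M_0r^{Q/p_0}.
\end{equation}

\section{Flat trees}\label{s:flat}

In this section $\cT$ is a finite tree of $(\ve,e)$-flat cubes with top $T\subset S$. The number $\ve$ is small and is chosen after all other constants of the section. We normalize so that $z_T=0$ and $\ell(T)=1$, we work in $B(0,10)$, and we put $x_P=x-x(z_P)$.

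Let $C_2$ be a large constant. For $P\in\cT$, let $A_P$ minimize
$$\beta_P^2=\ell(P)^{-n-2}\int_{B(z_P,C_2\ell(P))}A^2\,d\mu$$
among the affine functions $A$ with $XA=1$. Then $\beta(P)\lesssim\beta_P\lesssim\ve$.

By flatness and regularity, an affine function with $XA=0$ is controlled near $P$ by its $L^2(\mu)$ average on any ball of radius $\asymp\ell(P)$ centred on $E$ near $P$. This has three consequences. First, $|A_P-x_P|\lesssim\ve\ell(P)$ near $P$. Second, $|A_P-A_{P'}|\lesssim(\beta_P+\beta_{P'})\ell(P)$ there, for neighbouring cubes of $\cT$. Third, $\beta_P$ is comparable to the usual $\beta$-number of the same ball. Since (U2) does not depend on the dilation factor of the balls, it implies $\sum_{\cT}\beta_P^2\mu(P)\lesssim1$.

Define the $1$-Lipschitz function
$$\rho(p)=\min_{P\in\cT}\big(\ell(P)+d(p,z_P)\big).$$
Cover $\G$ by balls $B_i=B(p_i,\rho_i/100)$, where $\rho_i=\rho(p_i)$, such that the balls $50B_i$ have bounded overlap. Let $\chi_i$ be a subordinate partition of unity with $|\nabla^k\chi_i|\lesssim_k\rho_i^{-k}$. Choose $P_i\in\cT$ with $\ell(P_i)\asymp\rho_i$ and $d(p_i,z_{P_i})\lesssim\rho_i$, and put
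$$D=\sum\chi_iA_{P_i},\qquad\tilde\rho=\sum\chi_i\rho_i,\qquad[c]=\sum_{k=1}^s\rho^k|\nabla^kc|,\qquad\gamma=[\nabla D].$$
The estimates for $A_P$ give $\gamma\lesssim1$,
\begin{equation}\label{e:D}
|\nabla D-e|\lesssim\ve,\qquad|D-x_{P_i}|+\big||D|-\dist(\cdot,E)\big|\lesssim\ve\rho\quad\text{on }B_i,
\end{equation}
and
\begin{equation}\label{e:gamma}
\int_{B(0,10)}\frac{\gamma^2}{\rho}\lesssim\sum_{P\in\cT}\beta_P^2\mu(P).
\end{equation}

Fix a small constant $\tau$, and a smooth nondecreasing function $\zeta_0$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put
$$\Omega^\pm=\{\pm D>\tau\tilde\rho\},\qquad\zeta=\zeta_0(D/\tau\tilde\rho),\qquad d\lambda=X\zeta\,dp .$$
On $\Omega^+$ we have $D\asymp\rho\asymp\dist(\cdot,E)$. Where $|D|\le3\tau\tilde\rho$ we have $\tilde\rho\nabla(D/\tilde\rho)=e+O(\ve+\tau)$. Thus $\Omega^+$ is preserved by motion in the direction $e$, and $|\nabla\zeta|\lesssim X\zeta$.

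Call $B_i$ \emph{central} if it meets $\{|D|\le3\tau\tilde\rho\}$. A central ball has $\mu(50B_i)\asymp\rho_i^n$. Therefore
\begin{equation}\label{e:central}
\sum_{B_i\text{ central}}\rho_i^n\lesssim1,\qquad\lambda(B(p,r))\lesssim r^n .
\end{equation}

If $P\in\Stop(\cT)$, then $\rho\asymp\ell(P)$ on the ball $B_P=B(z_P,c_0\ell(P)/2)$, and these balls are disjoint. For small $\tau$, the function $\zeta$ rises from $0$ to $1$ inside $B_P$ along every line in the direction $e$ that meets $B(z_P,\tau^2\ell(P))$. Hence
\begin{equation}\label{e:stop}
\lambda(B_P)\gtrsim\mu(P),\qquad P\in\Stop(\cT).
\end{equation}

Finally, let $\Lambda$ be large and let $P$ be $\Lambda^2$-interior. Then $\rho\lesssim\ell(P)/\Lambda^2$ on $E\cap B(z_P,3\Lambda\ell(P))$. So \eqref{e:D} gives, for $\ve$ small in terms of $\Lambda$,
\begin{equation}\label{e:half}
\zeta=\one_{\{x_P>0\}}\quad\text{on }B(z_P,\Lambda\ell(P))\cap\{|x_P|>\ell(P)/\Lambda\}.
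\end{equation}
In particular $\int g_0\,d\lambda=-\int\zeta Xg_0\gtrsim\ell(P)^n$ for a standard bump function $g_0\in\Lip_1(P)$.

Fix a smooth function $\chi$ with $\one_{B(0,3)}\le\chi\le\one_{B(0,4)}$, and put $w=\chi\zeta$.

\begin{lemma}\label{l:parts}
Let $\psi$ and $c$ be smooth in $\Omega^+$, with $[\psi]+|c|+[c]\lesssim1$. Put
$$\cE(c,\psi)=1+\int w\,(\gamma+[c])\,[\psi]\,\rho^{-1}.$$
\begin{itemize}
\item[(a)] If $Z\in V_k$ and $k\ge2$, then $|\int wD^{k-1}c\,Z\psi|\lesssim_Z\cE(c,\psi)$.
\item[(b)] If $|\psi|\lesssim1$ on $\Omega^+\setminus B(0,2)$, then
$$\int\chi\psi\,d\lambda=\int wD\,\frac{XD}{|\nabla D|^2}\,\cL\psi+O(\cE(1,\psi)).$$
\end{itemize}
\end{lemma}

\begin{proof}
In the integrations by parts below, all terms in which $w$ is differentiated are $O(1)$ by \eqref{e:central}.

(a) Let $c'=c/(kXD)$, so that $D^{k-1}c=c'X(D^k)$. Then
$$\int wD^{k-1}cZ\psi=-\int wD^kc'\,ZX\psi-\int wD^kc'\,[X,Z]\psi+O(\cE(c,\psi)).$$
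Since $k\ge2$, we have $|ZD|\lesssim\gamma\rho^{1-k}$, and so $|Z(D^kc')|\lesssim\gamma+[c]$. Moving $Z$ off $X\psi$ shows that the first integral is $O(\cE(c,\psi))$. The second has the original form, with $[X,Z]\in V_{k+1}$. As $V_{s+1}=0$, the claim follows by downward induction on $k$.

(b) We have $\int\chi\psi\,d\lambda=-\int wX\psi+O(1)$. Write $X=a\,\nabla D\cdot\nabla+Y$ with $a=XD/|\nabla D|^2$. Then $Y$ is horizontal, $YD=0$, and the coefficients of $Y$ are smooth functions of $\nabla D$. First,
$$\int wa\nabla D\cdot\nabla\psi=-\int wDa\,\cL\psi+O(\cE(1,\psi)).$$
Next let $N=X/XD$, so that $ND=1$. Then
$$\int wY\psi=-\int wD\,YN\psi-\int wD\,[N,Y]\psi+O(\cE(1,\psi)).$$
In the first integral we move $Y$ off $N\psi$ and use $YD=0$ and $|\dv Y|\lesssim\gamma/\rho$. The field $[N,Y]$ is the sum of a horizontal field of size $O(\gamma/\rho)$ and of fields in $V_2$ multiplied by smooth functions of $\nabla D$. So (a) bounds the second integral.
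\end{proof}

\section{Necessary conditions}

In this section $E$ is uniformly rectifiable. We use (U1) for one small $\ve$. Let
$$\alpha(P)=\inf_{\sigma'\text{ flat}}\ \sup_{g\in\Lip_2(P)}\ell(P)^{-n}\Big|\int g\,d\mu-\int g\,d\sigma'\Big|.$$

\begin{lemma}\label{l:alpha}
We have $\sum_{P\subset S}\alpha(P)^2\mu(P)\lesssim\mu(S)$ for every cube $S$.
\end{lemma}

\begin{proof}
By (U1) and Lemma \ref{l:edge}, it suffices to sum over the interior cubes of a finite flat tree. Let $P$ be such a cube, $\ell=\ell(P)$, and $g\in\Lip_2(P)$.

Let $o(P)$ be the coefficient of Lemma \ref{l:bessel} for the measure $\mu+\lambda$ on $B(0,10)$ and for $b=d\mu/d(\mu+\lambda)$. Subtracting a multiple of $g_0$ from $g$, we obtain
$$\int g\,d\mu=\theta\int g\,d\lambda+O(o(P)\ell^n),\qquad\theta=\int g_0\,d\mu\Big/\int g_0\,d\lambda\asymp1 .$$
The flat measure $\sigma'=X\one_{\{A_P>0\}}$ satisfies
$$\Big|\int g\,d\lambda-\int g\,d\sigma'\Big|\le\ell^{-1}\int_{B(z_P,2\ell)}|\zeta-\one_{\{A_P>0\}}|.$$
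Consider a line in the direction $e$, and let $q$ be its point with $D(q)=0$. The integral of $|\zeta-\one_{\{A_P>0\}}|$ along this line is $\lesssim\rho(q)+|A_P(q)|$. The lines that meet a central ball $B_i$ have measure $\lesssim\rho_i^n\asymp\mu(50B_i)$. Hence
$$\alpha(P)\lesssim o(P)+\beta_P+\ell^{-n}\int_{B(z_P,C_2\ell)}\frac\rho\ell\,d\mu .$$
Each term is square summable against $\mu(P)$. For the last one, note that $\rho\lesssim\ell$ on the ball and sum a geometric series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nec}]
Fix $S$ and a finite flat tree $\cT$ with top $T\subset S$, normalized as in Section \ref{s:flat}. We first show that
\begin{equation}\label{e:usfe}
\int w[F]^2\rho^{-1}\lesssim1 .
\end{equation}

If $\nu$ is replaced by a flat measure, the integrals that define $\nabla^kF$, $k\ge1$, converge off the hyperplane and vanish there. Indeed, for the measure $\sigma$, the renormalized potentials differ from $-|x|/2$ and $e\operatorname{sgn}(x)/2$ by entire harmonic functions of subquadratic and sublinear growth, respectively. By the interior estimates, these differences are affine and constant, respectively.

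The optimal flat measures of a cube $P$ and of its parent $P^{(1)}$ differ in density, direction and normalized position by $O(\alpha(P)+\alpha(P^{(1)}))$ when this number is small. To see this, test against $g_0$ and against $g_0$ times the distance to one of the planes. Now subtract from $\nu$ the flat measure of $P_i$ and split the kernel into dyadic annuli. On $B_i\cap\Omega^+$ this gives
$$[F]\lesssim\sum_{k\ge0}2^{-k}\alpha(P_i^{(k)}),$$
where $P_i^{(k)}$ is the $k$th ancestor and $\alpha$ is replaced by $1$ for cubes larger than $T$. If one of the first few terms is not small, the bound holds simply because $[F]\lesssim1$. Lemma \ref{l:alpha} now gives \eqref{e:usfe}.

For each cube $P$, let $F_P$ be the value of $F$ at some point of $U(P)$. Apply Lemma \ref{l:parts}(b) to $\psi=(1+|F-F_T|^2)^{1/2}$. By \eqref{e:gamma} and \eqref{e:usfe}, the error term is $O(1)$. The function $\cL\psi$ is the sum of a term $O(|\nabla F|^2)$ and of bounded multiples of the components of $\cL F$. We have $\cL f=0$ and
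$$\cL X_iu=\sum_j\big(2[X_j,X_i]X_ju+[X_j,[X_j,X_i]]u\big).$$
The coefficients $c$ that multiply these terms satisfy $|c|\lesssim1$ and $[c]\lesssim\gamma+[F]$. The terms $[X_j,X_i]X_ju$ therefore contribute $O(1)$, by Lemma \ref{l:parts}(a).

The remaining terms have the form $\int wD^{k-2}c\,Zu$ with $Z\in V_k$ and $k=3$. For any $k\ge3$, one integration by parts in $X$ turns such an integral into
$$-\int wD^{k-1}c'\,ZXu-\int wD^{k-1}c'\,[X,Z]u+O(1),\qquad c'=\frac c{(k-1)XD}.$$
The first integral is $O(1)$ by Lemma \ref{l:parts}(a). The second has the same form as before, with $k+1$ in place of $k$. So all these terms are $O(1)$.

Thus $\int\chi\psi\,d\lambda\lesssim1$. By \eqref{e:stop} and \eqref{e:trunc},
\begin{equation}\label{e:tree}
\sum_{P\in\Stop(\cT)}|F_P-F_T|\,\mu(P)\lesssim\mu(T).
\end{equation}

Now fix $r<\ell(S)$ and cut the trees of (U1) at size $r$. The value $F_P$ changes by $O(1)$ from a cube to a child, and $F_S=O(1)$. Telescoping along each chain of cubes, and using \eqref{e:tree} and \eqref{e:trunc}, we obtain
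$$\int_S\big(|\cR_r\nu|+|\cR_r^*\nu|\big)\,d\mu\lesssim\mu(S).$$
For $r\ge\ell(S)$ this is trivial. Because cubes have small boundaries, $\nu$ may be replaced here by $\mu|_S$. These testing conditions give the BMO and weak boundedness hypotheses of the $T(1)$ theorem \cite{Ch}, uniformly in $r$, and the theorem follows.
\end{proof}

\section{Sufficient conditions}\label{s:suff}

In this section $E$ is any $n$-regular set. We fix $S$ and $M_*$, and hence $u$, $f$, $M_0$ and the good cubes. The number $\ve$ is fixed and sufficiently small in terms of $\G$, $C_0$ and $M_0$. All compactness arguments run over all data with these constants. Put $a_0=1/(2s)$.

\subsection{The Neumann problem and $\beta$-numbers}

\begin{lemma}\label{l:neu}
For every $\eta>0$ there is $\Lambda$ with the following property. Let $V:B(0,\Lambda)\to\R^m$ vanish where $x<-1/\Lambda$, and be the gradient of a harmonic function where $x>1/\Lambda$. Suppose that
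$$\int_{B(0,R)}|V|^2\le R^{Q+2a_0}\quad(1\le R\le\Lambda),\qquad\Big|\int V\cdot\nabla g\Big|\le\frac1\Lambda$$
for all $1$-Lipschitz $g$ supported in $B(0,\Lambda)$. Then there is $c\perp e$ such that $|V-c|\le\eta$ on $B(0,1/\eta)\cap\{x\ge\eta\}$.
\end{lemma}

\begin{proof}
Write $B_R^+=B(0,R)\cap\{x>0\}$. Along a sequence with $\Lambda\to\infty$, the fields $V$ converge to $\one_{\{x>0\}}\nabla v$, weakly in $L^2_{\rm loc}$ and locally uniformly in $\{x>0\}$. Here $v$ is harmonic and satisfies
\begin{equation}\label{e:neu}
\int_{x>0}\nabla v\cdot\nabla g=0,\qquad\|\nabla v\|_{L^2(B_R^+)}\lesssim_vR^{Q/2+b}\quad(R\ge1),
\end{equation}
for all compactly supported Lipschitz $g$, with $b=a_0$. It suffices to show that for $b<1/s$ every solution of \eqref{e:neu} is affine, with gradient orthogonal to $e$.

Left translations by $W$ preserve \eqref{e:neu}. After averaging over them with a smooth bump, we may assume that $v$ is smooth up to the boundary. Indeed, all derivatives along the level sets of $x$ are then locally square integrable, and $X^2v$ is a combination of such derivatives. So the Caccioppoli inequality holds on half-balls.

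Let $y\in W$, $R\ge|y|$ and $r=|y|^{1/s}R^{1-1/s}$. We claim that
\begin{equation}\label{e:diff}
\|v(y\,\cdot)-v\|_{L^2(B_R^+)}\lesssim r\,\|\nabla v\|_{L^2(B^+_{CR})}.
\end{equation}
Replacing $p$ by $p'=p\cdot Cre$ changes the left side by at most the right side. For large $C$, \eqref{e:conj} shows that $d(p',yp')$ is much smaller than $x(p')$. The Poincar\'e inequality on balls of radius $\asymp r$ then gives \eqref{e:diff}.

By \eqref{e:diff} and the Caccioppoli inequality, $v(y\,\cdot)-v$ satisfies \eqref{e:neu} with exponent $b-1/s$. Solutions with $b<-Q/2$ are constant. Arguing by induction in steps of $1/s$, we may therefore assume that $v(y\,\cdot)-v$ is affine. Its exponent is negative, so it is a constant $h(y)$.

The function $h$ is a continuous homomorphism $W\to\R$. By \eqref{e:diff} with $R=|y|$, it grows at most like $|y|^{1+b}$, and $1+b<2$. Hence $h=c\cdot\pi$ with $c\perp e$. Then $v-c\cdot\pi$ depends only on $x$, and \eqref{e:neu} forces it to be constant.
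\end{proof}

\begin{proposition}\label{p:beta}
If $\cT$ is a finite $\ve$-flat tree of good cubes with top $T$, then $\sum_{P\in\cT}\beta_P^2\mu(P)\lesssim\mu(T)$.
\end{proposition}

\begin{proof}
We use the notation of Section \ref{s:flat}. Let $a(P)$ be $\ell(P)$ times the supremum of $|\nabla^2u|$ over the sets $B_i\cap\Omega^+$ with $P_i=P$. By \eqref{e:good} we have $|\nabla u|\lesssim1$ on $\Omega^+$ and $a(P)\lesssim1$. We first bound
$$\Sigma=\sum_{P\in\cT}a(P)^2\mu(P).$$
Let $\eta$ be small and let $\Lambda\ge\Lambda(\eta)$ be large. Cubes that are not $\Lambda^2$-interior contribute $O_\Lambda(1)$ by Lemma \ref{l:edge}. So let $P$ be $\Lambda^2$-interior, $\ell=\ell(P)$, and $r=R\ell$ with $1\le R\le\Lambda$.

Put $L=Cr$ and $c_R=\nabla u(z_P\cdot Le)$. For large $C$, \eqref{e:conj} shows that right translation by $Le$ sends $B(z_P,r)$ into the ball $B(z_P\cdot Le,L/10)$, which lies in $\Omega^+$. Integrate along the segment from $q$ to $q\cdot Le$, and then inside this ball. For $q\in\Omega^+\cap B(z_P,r)$ we obtain
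\begin{equation}\label{e:chain}
|\nabla u(q)-c_R|\lesssim\sum a(P'),
\end{equation}
where the sum is over the $P'\in\cT$ with $d(q,z_{P'})\lesssim\ell(P')\lesssim r$. By the Cauchy--Schwarz inequality,
$$r^{-Q}\int_{B(z_P,r)}\zeta|\nabla u-c_R|^2\lesssim\Theta(P,R)^2:=r^{-n}\sum_{P'}\Big(\frac{\ell(P')}r\Big)^{1/2}a(P')^2\mu(P'),$$
where now $d(z_P,z_{P'})+\ell(P')\lesssim r$. Changing the order of summation gives
\begin{equation}\label{e:Theta}
\sum_P\Theta(P,R)^2\mu(P)\lesssim\Sigma,\qquad\text{uniformly in }R.
\end{equation}
Put $\Theta^*(P)=\max R^{-a_0}\Theta(P,R)$, the maximum being over dyadic $R\le\Lambda$. By telescoping, $|c_R-c_1|\lesssim R^{a_0}\Theta^*(P)$.

The functions $b=\nabla\zeta\cdot\nabla u/X\zeta$ and $\mathbf b=\nabla\zeta/X\zeta$ are bounded. Let $o(P)$ be the sum of their coefficients from Lemma \ref{l:bessel}, taken with respect to $\lambda$. Since $u$ is harmonic on the support of $\zeta$, the field $V=\zeta(\nabla u-c_1-c'e)$ satisfies
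$$\int V\cdot\nabla g=-\int g\,(b-c_1\cdot\mathbf b-c')\,d\lambda .$$
Choose $c'\in\R$ so that this vanishes for $g=g_0$. Then $|c'|\lesssim\Theta(P,1)$. Subtracting multiples of $g_0$, we see that $|\int V\cdot\nabla g|\lesssim_\Lambda o(P)\ell^n$ for all $g\in\Lip_\Lambda(P)$.

By \eqref{e:half}, Lemma \ref{l:neu} applies to $V/(C\Theta^*(P)+C_\Lambda o(P))$ after rescaling. Together with the interior estimates it yields
$$a(P)\lesssim\eta\,\Theta^*(P)+C_\Lambda o(P).$$
By \eqref{e:Theta} and Lemma \ref{l:bessel} we get $\Sigma\le C\eta^2\Sigma+C_\Lambda$, with $C$ independent of $\Lambda$. Since $\Sigma$ is finite, a small choice of $\eta$ gives $\Sigma\lesssim1$. The same holds for $\Omega^-$. From now on $a$ and $\Theta$ include both sides.

Let $P$ be interior and $R=C_2$. Let $L^\pm$ be the affine functions that agree with $u$ to first order at $z_P\cdot(\pm Le)$. If $y\in E\cap B(z_P,r)$, then $y\cdot(\pm te)\in\Omega^\pm$ for $t\ge\rho(y)$. Taylor's formula along these segments, together with \eqref{e:good}, gives
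$$|u(y)-L^\pm(y)|\lesssim\rho(y)+\sum\ell(P')a(P'),$$
with the sum as in \eqref{e:chain}. Consequently
\begin{equation}\label{e:jump}
\ell^{-n-2}\int_{B(z_P,r)}(L^--L^+)^2\,d\mu\lesssim\ell^{-n}\int_{B(z_P,r)}\frac{\rho^2}{\ell^2}\,d\mu+\Theta(P,C_2)^2.
\end{equation}
The right side is summable against $\mu(P)$, with sum $O(1)$.

It remains to show that the right side dominates $\beta_P^2$. This is trivial unless $\Theta(P,C_2)$ is small. In that case we use $\int\nabla u\cdot\nabla g_0=\int g_0\,d\mu\gtrsim\ell^n$. The strip $|x_P|\le\ell/\Lambda$ contributes little to the first integral, by the $L^{p_0}$ bound in \eqref{e:good}, if $\Lambda$ is large. On the two sides of the strip, $\nabla u$ is close to $\nabla L^\pm$ in mean. Hence $X(L^--L^+)\gtrsim1$. So a bounded multiple of $L^--L^+$ is a competitor in the definition of $\beta_P$, and \eqref{e:jump} finishes the proof.
\end{proof}

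\subsection{Walls}

Fix a level $0\le M\le M_0$. The constants below will not depend on $M$. A cube $P$ is \emph{$t$-admissible} if $\ell(P)\le\ell(S)/t$ and every $t$-neighbour $P'$ of $P$ is good and has $|f|\le M$ on $U(P')$. For a unit vector $\omega\in\R^m$, consider the function
$$\varphi=M-\omega\cdot f .$$
It is harmonic off $E$, and it is nonnegative on all these sets $U(P')$. Write $z_P^+=z_P\cdot\ell(P)e$.

\begin{lemma}\label{l:log}
Let $\cT$ be a finite tree of $(\ve,e)$-flat, $t$-admissible cubes, with $t$ large. If $\varphi(z_T^+)\le\delta$, then
$$\sum_{P\in\Stop(\cT)}\log\big(1+\varphi(z_P^+)/\delta\big)\,\mu(P)\lesssim\mu(T).$$
\end{lemma}

\begin{proof}
Let $\psi=\log(1+\varphi/\delta)\ge0$, so that $\cL\psi=-|\nabla\psi|^2$. By Harnack's inequality and the interior estimates, $\psi$ satisfies the hypotheses of Lemma \ref{l:parts}(b). Moreover, on $\Omega^+$ the quantity $[\psi]^2$ at a point $p$ is bounded by a multiple of the average of $\rho^2|\nabla\psi|^2$ over $B(p,c\rho(p))$.

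Put $I=\int wD|\nabla\psi|^2$. Discarding the central balls by \eqref{e:central}, we get $\int w[\psi]^2/\rho\lesssim1+I$. By \eqref{e:gamma} and Proposition \ref{p:beta}, $\cE(1,\psi)\lesssim1+I^{1/2}$. Hence
$$\int\chi\psi\,d\lambda\le-cI+C(1+I^{1/2})\lesssim1 .$$
We conclude by \eqref{e:stop} and Harnack's inequality.
\end{proof}

We shall often take a sequence of $t_j$-admissible cubes with $t_j\to\infty$, and rescale each to have centre $0$ and size $1$. Along a subsequence, $\mu_j\to\mu_\infty$ weakly, and $E_j\to E_\infty=\operatorname{supp}\mu_\infty$ locally in the Hausdorff sense. Also $u_j-u_j(0)\to u$, and $F_j\to F$ locally uniformly off $E_\infty$. By \eqref{e:good}, $F_j\to F$ in $L^1_{\rm loc}$ as well. The measure $\mu_\infty$ is regular, and
\begin{equation}\label{e:limit}
\cL u=-\mu_\infty,\qquad\cL f=\nabla\mu_\infty,\qquad|\nabla u|\le M_0,\qquad|f|\le M .
\end{equation}
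We call this a \emph{limit configuration}. In it $\varphi\ge0$, and $f=M\omega$ wherever $\varphi=0$. By the strong maximum principle, $\{\varphi=0\}$ is a union of components of $\G\setminus E_\infty$.

Let $\Omega$ be any union of components of $\G\setminus E_\infty$. Then
\begin{equation}\label{e:hb}
\nabla\one_\Omega=h\mu_\infty,\qquad\dv(\one_\Omega\nabla u)=b\mu_\infty,\qquad|h|+|b|\lesssim1 .
\end{equation}
To see this, cut off the $r$-neighbourhood of $E_\infty$ by a function with gradient $O(1/r)$. Then let $r\to0$, using the regularity of $\mu_\infty$. In particular $\Omega$ has locally finite perimeter.

We now use \cite[Theorem 1.2]{AKL}: at almost every point with respect to the perimeter, some blow-up of a set of locally finite perimeter is a vertical half-space. Take such a point $q$ which is also a Lebesgue point of $h$ and $b$, with $h(q)\ne0$. Along a subsequence of the corresponding radii, \eqref{e:hb} gives
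\begin{equation}\label{e:blow}
\one_\Omega\to\one_{\{x>0\}},\qquad\mu_\infty\to\sigma/|h(q)|,\qquad\dv(\one_\Omega\nabla u)\to b(q)\sigma/|h(q)|,
\end{equation}
where $x$ and $\sigma$ correspond to the direction $h(q)/|h(q)|$. By regularity, $|h(q)|\asymp1$. So the vector $(1,b(q))/|h(q)|$ belongs to a fixed compact set
$$\Xi=\{\theta(1,b):\ C^{-1}\le\theta\le C,\ |b|\le C\}.$$

\begin{df}
A cube $P$ is a \emph{$\delta$-wall} of type $\xi=(\theta,a)\in\Xi$ if there are $e$ and $\omega$ such that $P$ is $(\delta,e)$-flat, $\varphi(z_P^+)\le\delta$, and
$$\Big|\int g\,d\mu-\theta\int g\,d\sigma_P\Big|+\Big|\int_{x_P>0}\nabla u\cdot\nabla g+a\int g\,d\sigma_P\Big|\le\delta\,\ell(P)^n$$
for all $g\in\Lip_{1/\delta}(P)$. Here $\sigma_P=X\one_{\{x_P>0\}}$.
\end{df}

Thus $\theta$ is the density of the wall, and $a$ is the flux of $\nabla u$ on its upper side.

\begin{lemma}\label{l:wall}
In a limit configuration, let $\Omega\subset\{\varphi=0\}$ be a union of components, and let $\delta>0$. For $\mu_\infty$-a.e. $q$ with $h(q)\ne0$, the following holds. For all large $j$, the $j$th cube has a smaller $t_j$-neighbour which is a $\delta$-wall of type $(1,b(q))/|h(q)|$.
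\end{lemma}

\begin{proof}
Choose a radius $r$ far along the sequence in \eqref{e:blow}. Then choose $j$ large, and a cube $P$ of $E_j$ with size $\asymp r$ and distance $\le r$ from $q$. Supports of regular measures converge together with the measures, so $P$ is $\delta$-flat. Since $\Omega$ is a union of components, $z_P^+$ lies in a fixed compact subset of $\Omega$. There $\varphi_j\to0$. The last condition follows from \eqref{e:blow}.
\end{proof}

\begin{corollary}\label{c:hot}
For every $\delta>0$ there is $t$ with the following property. If $P$ is $t$-admissible and $\sup_{U(P)}|f|>M-1/t$, then some smaller $t$-neighbour of $P$ is a $\delta$-wall.
\end{corollary}

\begin{proof}
Otherwise there is a limit configuration in which $\Omega=\{\varphi=0\}$ is nonempty for some $\omega$. If $\Omega$ had full measure, then $f$ would be constant. By \eqref{e:limit}, $\mu_\infty$ would then be a Haar measure of $\G$, which is absurd. So $h\not\equiv0$, and Lemma \ref{l:wall} gives a contradiction.
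\end{proof}

The next lemma is the rigidity statement that takes the place of the flatness of sets with constant normal.

\begin{lemma}\label{l:rigid}
There is $R_0$, depending on $\ve$, with the following property. Consider a limit configuration, a union of components $\Omega$, and $(\theta,a)\in\Xi$. Suppose that
\begin{equation}\label{e:large}
E_\infty\cap B(0,R/2\ve)\subset\{|x|\le2\ve R\},\qquad R=2,4,8,\dots,
\end{equation}
and that
$$\int_{B(0,R_0)}\big(|h-e/\theta|^2+|b-a/\theta|^2\big)\,d\mu_\infty\le1/R_0 .$$
Then $E_\infty$ is $(\ve/2,e)$-flat at centre $0$ and size $1$.
\end{lemma}

\begin{proof}
Let $R_0\to\infty$ and pass to a further limit, using compactness in $BV_{\rm loc}$. It suffices to show that $E_\infty=\{x=0\}$ when \eqref{e:large} holds and
$$\theta\nabla\one_\Omega=e\mu_\infty,\qquad\dv(\one_\Omega\nabla u)=aX\one_\Omega .$$
In this case $\one_\Omega$ is nondecreasing in the direction $e$. So in each ball $B(0,cR/\ve)$, the set $\Omega$ contains the part above the strip in \eqref{e:large} and misses the part below it. The Lipschitz function $v=u-ax$ satisfies $\int_\Omega\nabla v\cdot\nabla g=0$ for all compactly supported Lipschitz $g$. So does $c\cdot\pi$ for every $c\perp e$.

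We claim that the bounded function
$$\Phi(R)^2=\min_{c\perp e}R^{-Q}\int_{\Omega\cap B(0,R)}|\nabla v-c|^2$$
vanishes identically. If not, choose a dyadic $R\ge2$ that maximizes $R^{-a_0}\Phi(R)$, and rescale it to $1$. After subtracting an affine function and multiplying by a constant, we have $\Phi(1)=1$ and $\int_{\Omega\cap B(0,R)}|\nabla v|^2\lesssim R^{Q+2a_0}$ for all $R\ge1$.

Apply Lemma \ref{l:neu} to a multiple of $\one_\Omega\nabla v$, with a small constant $\eta$. It gives an affine $A$ with $XA=0$ and $|\nabla A|\lesssim1$ such that $|v-A|\lesssim\eta$ on $B(0,3)\cap\{x\ge\eta\}$. For almost every $p\in\Omega\cap B(0,2)$, the segment from $p$ to $p\cdot2\eta e$ stays in $\Omega$ and ends in that region. Hence $\|v-A\|_{L^2(\Omega\cap B(0,2))}\lesssim\eta$. The Caccioppoli inequality gives $\Phi(1)\lesssim\eta$, a contradiction.

Thus $\nabla u$ is constant on $\Omega$. Following rays in the direction $e$, we see that $u$ equals a single affine function $L^+$ there, with $XL^+=a$. Since $\cL u=-\theta X\one_\Omega$, the same argument applies to $u-(a+\theta)x$ on the complement of $\Omega$. There $u$ equals an affine function $L^-$ with $XL^-=a+\theta$.

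Every point of $E_\infty=\operatorname{supp}X\one_\Omega$ is a limit of points from both sides. So $E_\infty$ lies in the hyperplane $\{L^+=L^-\}$. Then $\Omega$ is a half-space with normal $e$, and $E_\infty=\{x=0\}$.
\end{proof}

\subsection{Persistence of walls}

Fix a family $\cM$ of \emph{marked} cubes with the following property:
\begin{equation}\label{e:marks}
\begin{gathered}
\text{a chain of consecutive cubes that are }(\ve,e)\text{-flat}\\
\text{for a common }e\text{ contains at most one marked cube.}
\end{gathered}
\end{equation}
Fix also a finite tree $\cA$, and consider only cubes that are not larger than its top. Call $T$ \emph{$N$-quiet} if there is a subset of $E\cap B(z_T,N\ell(T))$, of measure at least $\mu(T)/N$, each point of which lies in at most $N$ cubes of $\cA\cap\cM$ of size $\le\ell(T)$. Cubes outside $\cA$ are $1$-quiet.

In the next lemma we allow $\cT$ to be empty, with $\Stop(\cT)=\{T\}$.

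\begin{lemma}\label{l:quiet}
Let $\cT$ be a tree with top $T$ and $\sum_{P\in\cT\cap\cM}\mu(P)\le N\mu(T)$. Suppose that cubes $P\in\Stop(\cT)$ of total measure at least $\mu(T)/N$ each have an $N$-quiet $N$-neighbour of size at most $\ell(P)$. Then $T$ is $N'$-quiet, where $N'$ depends only on $N$.
\end{lemma}

\begin{proof}
By the Vitali covering lemma, the union $Y$ of the sets attached to these neighbours has measure $\gtrsim_N\mu(T)$. Let $y\in Y$ come from $P$. It lies in $O_N(1)$ cubes of $\cA\cap\cM$ of size at most $\ell(P)$. Every larger cube that contains $y$ and has size at most $\ell(T)$ has a $C_N$-neighbour in $\cT$, namely an ancestor of $P$. By Lemma \ref{l:edge} and the hypothesis, the marked cubes with such a neighbour satisfy $\sum\mu(P')\lesssim_N\mu(T)$. Now apply Chebyshev's inequality on $Y$.
\end{proof}

\begin{proposition}\label{p:persist}
There are $\delta$, $t$ and $N$ such that, if all cubes of $\cA$ are $t$-admissible, then every $\delta$-wall is $N$-quiet.
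\end{proposition}

\begin{proof}
Fix $\xi_*=(L_*,0)$ with $L_*$ so large that $2(\xi_*-\xi)\cdot(1,b)\ge1$ for all $\xi\in\Xi$ and all $b$ allowed in \eqref{e:hb}. Define the \emph{rank} of a wall of type $\xi$ to be $|\xi-\xi_*|^2$. Let $\kappa>0$ be a small number, to be chosen in terms of $R_0$ and the fixed constants.

We prove the assertion for walls of rank at least $r$, by downward induction on $r\in\kappa\mathbb Z$. For large $r$ there are no such walls. So assume that it holds for rank at least $r+\kappa$, with constants $\delta_1,t_1,N_1$. Let $t\ge t_1$ be large and put $\delta=t^{-4}$. Let $T$ be a $\delta$-wall of rank at least $r$, with data $e$, $\omega$ and $\xi=(\theta,a)$.

Form a tree $\cT$ below $T$ by stopping at the first cube $P$ for which one of the following holds:
\begin{enumerate}
\item $P\notin\cA$;
\item a smaller $t$-neighbour of $P$ is a $\delta_1$-wall of rank at least $r+\kappa$;
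\item $\varphi(z_P^+)>t^{-3}$;
\item $P$ is not $(\ve,e)$-flat.
\end{enumerate}
Cubes of the first two kinds have quiet neighbours, and $\sum_{\cT\cap\cM}\mu(P)\le\mu(T)$ by \eqref{e:marks}. By Lemma \ref{l:quiet}, it suffices to show that for large $t$ the cubes of kinds (3) and (4) have total measure at most $\mu(T)/2$.

We may assume that $\cT$ is nonempty, and we normalize as in Section \ref{s:flat}. By Lemma \ref{l:log}, the cubes of kind (3) have total measure $\lesssim1/\log t$. It remains to treat kind (4). These cubes have size $\lesssim\delta/\ve$, because $T$ is $\delta$-flat.

\emph{Step 1: a function that separates the two sides.} Define $H=1$ where $\varphi\le t^{-2}$ and $H=0$ where $\varphi\ge t^{-1}$, and let $H$ be linear in $\log\varphi$ in between. By Harnack's inequality, $\varphi\lesssim t^{-3}$ on $\Omega^+$. So $H=1$ on $\Omega^+$.

We claim that $H=0$ on $\Omega^-$ for large $t$. Otherwise we let $t\to\infty$ and rescale at suitable cubes of $\cT$. This gives an $(\ve,e)$-flat limit configuration in which $\varphi$ vanishes on both sides. Thus $f=M\omega$ on $B(0,1)\cap\{|x|>\ve\}$. Test $\cL f=\nabla\mu_\infty$ against $x$ times a smooth bump function. The left side gives $O(\ve)$, and the right side has size $\gtrsim1$. This is a contradiction.

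\emph{Step 2: an almost positive functional.} Put $k=(k_1,k_2)=2(\xi_*-\xi)$ and
$$J(g)=k_1\int g\,d\mu-k_2\int H\,\nabla u\cdot\nabla g+(k\cdot\xi)\int H\,Xg .$$
Consider any limit configuration obtained by rescaling at cubes of $\cT$, or at their children, as $t\to\infty$. On compact sets off $E_\infty$, Harnack's inequality gives $|\nabla H|\lesssim1/\log t$. So along a subsequence, $H$ tends to a function that is constant on each component and vanishes where $\varphi>0$. This limit is an average of the indicators of its superlevel sets $\Omega\subset\{\varphi=0\}$.

With $\one_\Omega$ in place of $H$, the functional $J$ is integration against
$$\big(k\cdot(1,b)-(k\cdot\xi)\,h\cdot e\big)\,d\mu_\infty .$$
Where $h=0$, this density is at least $1$. Where $h\ne0$, put $\xi'=(1,b)/|h|$. No cube of $\cT$ is of kind (2), so Lemma \ref{l:wall} shows that $|\xi'-\xi_*|^2\le|\xi-\xi_*|^2+\kappa$ almost everywhere. Equivalently,
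$$k\cdot\xi'\ge k\cdot\xi+|\xi'-\xi|^2-\kappa .$$
So the density is at least $(k\cdot\xi)(|h|-h\cdot e)+|h|(|\xi'-\xi|^2-\kappa)$. Here $|h|\asymp1$ and $k\cdot\xi\gtrsim1$. In both cases, then, the density is at least
\begin{equation}\label{e:density}
c\big(|h-e/\theta|^2+|b-a/\theta|^2\big)-C\kappa,
\end{equation}
with $c$ and $C$ independent of $\kappa$ and of the step of the induction.

\emph{Step 3: three estimates for large $t$.} Each of them follows by contradiction, after passing to a limit as in Step 2.

First, let $0\le g\le\chi$ and $|\nabla g|\lesssim1/\rho$. If $B_i$ is central, then \eqref{e:density} gives $J(\chi_ig)\ge-C\kappa\rho_i^n$. If $B_i$ is not central, then on $B_i$ the function $H$ is constant, $u$ is harmonic and $\mu$ vanishes. So $J(\chi_ig)=0$. By \eqref{e:central},
\begin{equation}\label{e:J1}
J(g)\ge-C\kappa .
\end{equation}

Second, let $P$ be of kind (4). Let $g_P$ be the standard Lipschitz cutoff which equals $1$ on $B(z_P,R_0\ell(P))$ and is supported in the doubled ball. The ancestors of $P$ are flat, and their number tends to infinity with $t$. So a limit at such cubes satisfies \eqref{e:large}, but it is not $(\ve/2,e)$-flat. Apply Lemma \ref{l:rigid} and \eqref{e:density} to each superlevel set $\Omega$. If $\kappa$ is small in terms of $R_0$, we obtain
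\begin{equation}\label{e:J2}
J(g_P)\ge cR_0^{-1}\ell(P)^n .
\end{equation}

Third, in a limit at $T$ we have $E_\infty=\{x=0\}$, and $H\to\one_{\{x>0\}}$ by Step 1. The definition of a wall shows that $J(\chi)$ tends to $(k_1\theta+k_2a-k\cdot\xi)\int\chi\,d\sigma=0$. Hence
\begin{equation}\label{e:J3}
J(\chi)\le\kappa .
\end{equation}

\emph{Step 4: summation.} By the Vitali covering lemma, choose cubes $P$ of kind (4) for which the supports of the $g_P$ are disjoint and which carry a proportion $\gtrsim R_0^{-n}$ of the total measure of that kind. These supports lie in $B(0,2)$, and $\rho\lesssim R_0\ell(P)$ on the support of $g_P$. So \eqref{e:J1} applies to $g=\chi-\sum g_P$. Together with \eqref{e:J2} and \eqref{e:J3}, this shows that the cubes of kind (4) have total measure $\lesssim R_0^{n+1}\kappa$. For small $\kappa$ this is at most $\mu(T)/4$, and the induction is complete.
\end{proof}

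\begin{proposition}\label{p:marks}
If $\cM$ satisfies \eqref{e:marks}, then the good marked cubes satisfy $\sum\mu(P)\lesssim_\ve\mu(S)$.
\end{proposition}

\begin{proof}
Take $\delta$ from Proposition \ref{p:persist}. Take $t$ large enough both for that proposition and for Corollary \ref{c:hot}. We prove the following statement for all $M\le M_0$.

\emph{There is $C_M$ such that, if $\cA_0$ is a finite tree of good cubes with top $T_0$ and $|f|\le M$ on $U(P)$ for all $P\in\cA_0$, then $\sum_{\cA_0\cap\cM}\mu(P)\le C_M\mu(T_0)$.}

For $M<0$ the tree is empty. Assume that the statement holds for $M-1/t$. By Lemma \ref{l:edge}, the cubes of $\cA_0$ that are not $t$-interior satisfy $\sum\mu(P)\lesssim_t\mu(T_0)$. The remaining cubes are $t$-admissible at level $M$. They split into trees whose tops are children of non-interior cubes. So it suffices to prove the estimate for one such tree $\cA$.

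Let $T\in\cA$. Stop below $T$ when a cube leaves $\cA$ or has $\sup_{U(P)}|f|>M-1/t$. The induction hypothesis bounds the marked cubes of the resulting tree. Its stopping cubes cover $T$. Each of them is either outside $\cA$, or has a quiet neighbour by Corollary \ref{c:hot} and Proposition \ref{p:persist}. By Lemma \ref{l:quiet}, every $T$ is therefore $N$-quiet, for a uniform $N$.

Given $S'\in\cA$, apply this to a cube $T\ni z_{S'}$ with $\ell(T)\asymp\ell(S')/N$, small enough that $E\cap B(z_T,N\ell(T))\subset S'$. This verifies the hypothesis of Lemma \ref{l:JN} for the indicator of $\cA\cap\cM$, and the statement follows for $M$.

After finitely many steps we reach $M=M_0$. By \eqref{e:good}, this case covers every finite truncation of the tree of good cubes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:suff}]
By Cotlar's inequality, the maximal truncations of $\cR$ and $\cR^*$ are bounded in $L^2(\mu)$. So we can fix $M_*$ such that, for every cube $S$, the points in the definition of good cubes make up at least half of $S$. It suffices to prove (U1) for small $\ve$.

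Starting from any given cube, decompose its subcubes as follows. Take a maximal cube $T$ that has not yet been used. If $T$ is not $(\ve^2,e)$-flat for any $e$, declare it exceptional. Otherwise choose such a direction $e_T$, and take the maximal tree of $(\ve,e_T)$-flat cubes with top $T$. Mark the exceptional cubes and the tops.

Suppose that a chain of consecutive cubes is $(\ve^2,e)$-flat, and let $T$ be its first marked cube. Then $T$ is a top, and $e_T=\pm e+O(\ve^4)$. So the rest of the chain belongs to the tree of $T$. Hence \eqref{e:marks} holds with $\ve^2$ in place of $\ve$.

By Proposition \ref{p:marks} and Chebyshev's inequality, a quarter of every cube $S$ lies in boundedly many marked subcubes of $S$. Lemma \ref{l:JN} gives (U1).

Now fix one small $\ve$ and decompose the subcubes of $S$ as in (U1). The good cubes of each flat tree form a flat tree. By Proposition \ref{p:beta}, the good cubes satisfy $\sum\beta(P)^2\mu(P)\lesssim\mu(S)$. Chebyshev's inequality and Lemma \ref{l:JN} give (U2).
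\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dens}]
First let $E$ be a compact $n$-regular set. Apply Proposition \ref{p:marks} for each $M_*\in\mathbb N$ to the decomposition just constructed. We see that almost every point at which the maximal truncations of $\cR\mu$ and $\cR^*\mu$ are finite lies in finitely many marked cubes. It therefore lies on an infinite branch of a flat tree.

Two points on infinite branches of the same tree satisfy $|x(p)-x(q)|\lesssim\ve\,d(p,q)$. This is the cone condition, so such points lie on an intrinsic Lipschitz graph \cite{FS}.

Since the Riesz transform is bounded in $L^2(\mathfrak m)$, the maximal truncations of $\cR$ and $\cR^*$ map finite measures into $L^{1,\infty}(\mathfrak m)$; see \cite{NTrV}. So the two maximal functions above are finite $\mathfrak m$-a.e., for any such $E$. As $\mathfrak m\ll\ha^n$, it remains to cover $\mathfrak m$-almost all of $\G$ by countably many compact regular sets. We follow the argument of Pajot used in \cite{NToV2}.

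The measure $\mathfrak m$ is pointwise doubling, so the density theorem holds for it. Hence it is carried by countably many compact sets $Y_2$ with the following property. There is a compact set $Y_1\supset Y_2$ such that, for $r\le1$ and with constants depending on these sets,
$$\mathfrak m(B(y,r))\gtrsim r^n\quad(y\in Y_1),\qquad\mathfrak m(Y_1\cap B(y,r))\gtrsim r^n\quad(y\in Y_2).$$
Choose disjoint balls $B_i=B(y_i,r_i)$, with $y_i\in Y_1\setminus Y_2$ and $r_i=\dist(y_i,Y_2)/20$, such that the balls $5B_i$ cover $Y_1\setminus Y_2$. In each $\frac12B_i$ place a translated and dilated copy of a fixed compact $n$-regular set, with diameter $\asymp r_i$. The closure of a David cube of a hyperplane will do.

The $i$th copy has measure $\asymp r_i^n\asymp\mathfrak m(B_i)\asymp\mathfrak m(5B_i)$. Let $E$ be the union of $Y_2$ and these copies, equipped with $\mathfrak m|_{Y_2}$ plus the Hausdorff measure of the copies. The upper regularity bound follows from the disjointness of the $B_i$. The lower bound follows from the second inequality above and the regularity of the copies. So $E$ is a compact regular set containing $Y_2$.
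\end{proof}

\end{document}
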